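# The sharp dilation inequality for even log-concave measures, and the complex S-inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $1-\mu(tK)\le(1-\mu(K))^t$ for every even log-concave probability measure $\mu$ on $\mathbb R^n$, every symmetric convex set $K$ and every $t\ge1$. The exponent $t$ is optimal and replaces the exponent $(t+1)/2$ of Lovász and Simonovits. Consequently $\operatorname{Ent}_\mu f\le\int\langle x,\nabla f\rangle\,d\mu$ for even quasi-convex $f$. This halves the constant in a theorem of Tsuji, and the new constant is optimal for each such measure with a density. The proof rests on a partition of space adapted to $K$. The same partition gives the sharp result for even $s$-concave measures, a short proof of the Gaussian S-inequality, and a proof of the complex S-inequality conjectured by Pełczyński.

## 1. Introduction

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and let $d=\dim_{\mathbb R}\mathbb F$. A set, function or measure on $\mathbb F^n$ is *symmetric* if it is invariant under $x\mapsto\omega x$ for all $\omega\in\mathbb F$ with $|\omega|=1$. This means *even* over $\mathbb R$ and *circled* over $\mathbb C$. All sets are Borel, and $\mu$ is always a probability measure.

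For $-\infty<s<1$, the measure $\mu$ is *$s$-concave* if
$$\mu((1-\theta)A+\theta B)\ge\big((1-\theta)\mu(A)^s+\theta\mu(B)^s\big)^{1/s}$$
for all $\theta\in(0,1)$ and all compact $A,B$ of positive measure. For $s=0$ the right side is the geometric mean, and $\mu$ is called log-concave. The uniform measure on a convex body in $\mathbb R^n$ is $1/n$-concave. Put
$$G_s(r)=1-(1-sr)_+^{1/s}\quad(s\ne0),\qquad G_0(r)=1-e^{-r},\qquad r\ge0 .$$

### 1.1. Previous results

Following Tsuji [Ts], say that $\mu$ on $\mathbb R^n$ satisfies the *dilation inequality with constant $\kappa$* if
$$\liminf_{\varepsilon\downarrow0}\frac{\mu\big(\frac{1+\varepsilon}{1-\varepsilon}K\big)-\mu(K)}{\varepsilon}\ge-\kappa\,(1-\mu(K))\log(1-\mu(K))\tag{1}$$
for all symmetric open convex $K$. Write $\operatorname{Ent}_\mu f=\int f\log f\,d\mu-\int f\,d\mu\,\log\int f\,d\mu$. The main theorem of [Ts] states that (1) implies
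$$\operatorname{Ent}_\mu f\le\frac2\kappa\int\langle x,\nabla f\rangle\,d\mu\tag{2}$$
for sufficiently regular even quasi-convex $f\ge0$. A converse is also proved there, so any improvement of the constant in (2) must come from $\kappa$. Tsuji has $\kappa=1$ for log-concave measures. He obtains $\kappa=2$ for even log-concave measures on the line and for the Gaussian measure.

The value $\kappa=1$ comes from the inequality
$$1-\mu(tK)\le(1-\mu(K))^{(t+1)/2},\qquad t\ge1,\tag{3}$$
of Lovász and Simonovits [LS], which refines Borell's lemma [B1]; see also [G, NSV]. Its $s$-concave version is due to Guédon [G], Bobkov–Nazarov [BN] and Fradelizi [F]:
$$\mu(K)\ge G_s(\lambda)\ \Longrightarrow\ \mu(tK)\ge G_s\big(\tfrac{t+1}2\lambda\big).\tag{4}$$
These results do not assume that $\mu$ is even, and in that generality they are optimal. For example, the density $e^{-(x+1)}\mathbf 1_{x>-1}$ and $K=[-1,1]$ give equality in (3). To my knowledge, (3) and (4) have also been the best bounds of this form for general even measures.

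Sharp results for symmetric measures in all dimensions were known in the following cases.

* **Real Gaussian measure.** Latała and Oleszkiewicz [LO] proved the S-inequality: among symmetric convex sets of given measure, slabs grow most slowly under dilation.
* **Product exponential measure.** Nayar and Tkocz [NT1, NT2] proved the S-inequality for this and some related product measures, for *unconditional* sets (ideals).
* **Complex Gaussian measure.** Pełczyński conjectured that the cylinders $\{|z_1|\le r\}$ are extremal among circled convex sets (see [Tk, NT2]). Tkocz [Tk] proved this as long as the measures involved do not exceed a constant $c>0.64$. Nayar and Tkocz [NT1] proved it for complete Reinhardt sets.

The recently announced proof of the logarithmic Brunn–Minkowski conjecture [O] gives log-concavity of $u\mapsto\mu(e^uK)$ for even log-concave $\mu$. That property alone does not imply the bounds below, and we do not use it.

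### 1.2. New results

**Theorem 1.** *Let $\mathbb F$, the measure $\mu$ on $\mathbb F^n$, and the function $G$ be as in one of the following cases.*

* **(A)** *$\mathbb F=\mathbb R$, $\mu$ is even and $s$-concave, and $G=G_s$.*
* **(B)** *$\mathbb F=\mathbb C$, $\mu$ is circled and log-concave, and $G(r)=1-(1+r)e^{-r}$.*
* **(C)** *$\mathbb F=\mathbb R$ or $\mathbb C$, $\mu$ has density proportional to $e^{-|x|^2/2}$, and $G(r)=\mu\{|x_1|\le r\}$.*

*Then for every symmetric convex $K\subset\mathbb F^n$, every $\lambda>0$ and every $t\ge1$,*
$$\mu(K)\ge G(\lambda)\ \Longrightarrow\ \mu(tK)\ge G(t\lambda).\tag{5}$$
*In particular, every even log-concave $\mu$ on $\mathbb R^n$ satisfies*
$$1-\mu(tK)\le(1-\mu(K))^t,\qquad t\ge1,\tag{6}$$
*and hence satisfies (1) with $\kappa=2$.*

Each case is sharp. For $K=\{|x_1|\le\lambda\}$ we have $\mu(tK)=G(t\lambda)$ for all $t>0$ in case (C). The same holds in case (B), and in case (A) with $s=0$, when the density is proportional to $e^{-\sum|x_k|}$. For $s\ne0$ it holds for the density $\frac12(1-s|x_1|)_+^{1/s-1}$ on a coordinate axis.

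Thus (6) includes the S-inequality for the product exponential measure and *all* symmetric convex sets. The complex case of (C) is Pełczyński's conjecture. It reads
$$1-\mu(tK)\le(1-\mu(K))^{t^2},\qquad t\ge1 .$$
The real case of (C) is the theorem of [LO], for which only the proof is new.

The next result is the sharp form of (2), with a refinement for $s$-concave measures. Norms are taken in $L^p(\mu)$.

**Theorem 2.** *Let $\mu$ be an even $s$-concave measure on $\mathbb R^n$ with a density, and let $\Omega$ be the interior of its support. Let $f:\Omega\to[0,\infty)$ be continuous, even, quasi-convex, $\mu$-integrable, and locally Lipschitz on $\{f>f(0)\}$. Set $\nabla f=0$ on $\{f=f(0)\}$.*

1. *If $s=0$, then*
$$\operatorname{Ent}_\mu f\le\int\langle x,\nabla f\rangle\,d\mu .\tag{7}$$
*For each such $\mu$, the constant $1$ in (7) and the constant $\kappa=2$ in (1) are optimal.*

2. *If $s\ne0$, then*
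$$\frac{\|f\|_{1/(1-s)}-\|f\|_1}{s}\le\int\langle x,\nabla f\rangle\,d\mu .$$
*In particular, for the uniform measure on a symmetric convex body in dimension $n\ge2$,*
$$\|f\|_{n/(n-1)}\le\|f\|_1+\frac1n\int\langle x,\nabla f\rangle\,d\mu .$$

3. *If $s=0$, then every even quasi-convex Borel function $g:\Omega\to[0,\infty)$ satisfies $\|g(\tfrac pq\,\cdot)\|_q\le\|g\|_p$ for $0<p\le q<\infty$.*

We also obtain the optimal Kahane–Khintchine constants. As usual, $\|\cdot\|_0$ denotes the geometric mean.

**Theorem 3.** *Assume case (A) with $s\ge0$, case (B), or case (C). Let $R$ be a random variable with distribution function $G$. Let $N$ be a seminorm on $\mathbb F^n$ (over $\mathbb F$) that is not $\mu$-a.e. zero. Then*
$$\frac{\|N\|_q}{\|N\|_p}\le\frac{\|R\|_q}{\|R\|_p},\qquad -d<p<q<\infty .$$
*In particular, for every even log-concave $\mu$ on $\mathbb R^n$,*
$$\|N\|_q\le\frac{\Gamma(q+1)^{1/q}}{\Gamma(p+1)^{1/p}}\,\|N\|_p,\qquad -1<p<q<\infty .\tag{8}$$

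Equality holds for $N=|x_1|$ in the examples following Theorem 1. Inequality (8) is classical when $N$ is the modulus of a linear functional. It is proved in [NT1, NT2] for unconditional norms, positive exponents and the product exponential measure. For general norms and $1\le p<q$, Borell's lemma gives the constant $Cq/p$, and [Ts] gives $(q/p)^2$.

### 1.3. The method

Suppose $K$ is a symmetric polytope in $\mathbb R^n$. We divide space into convex cells, one for each facet, so that $K$ occupies the same fraction of the measure of every cell. Inside a cell, $K$ is cut out by a single inequality $\ell\le1$. By symmetry the cell lies in $\{\ell\ge0\}$. The resulting one-dimensional problem therefore starts at $0$ rather than at $-1$, and this turns $(t+1)/2$ into $t$.

Cutting space into convex pieces while preserving a proportion is the principle behind localization [LS]. Inside $K$, our cells are those of a weighted straight skeleton [A]. We find the weights by minimization, as in semi-discrete optimal transport [AHA]. The reduction of (5) to an infinitesimal statement follows [KS, LO].

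## 2. Standard facts

We use the following results of Borell [B1, B2] and Prékopa [P].

* An $s$-concave measure has a density $w$ on the affine hull of its support. One can take $w$ quasi-concave, finite and continuous on the relative interior of the support, and zero elsewhere. If $s=0$, then $w$ is log-concave.
* Linear images of $s$-concave measures are $s$-concave.
* Integrating a log-concave function over some of its variables gives a log-concave function.

If $\mu$ is symmetric, the affine hull of its support is an $\mathbb F$-linear subspace and $w$ is symmetric. Quasi-concavity then gives
$$w(ux)\le w(x)\le w(0)<\infty\qquad(u\ge1).\tag{9}$$
Theorem 1 is trivial for $\mu=\delta_0$. Otherwise we restrict to the span of the support. **From now on, $\mu$ has a density $w$ on $\mathbb F^n$.**

## 3. The balanced partition

In this section and the next, $\ell_1,\dots,\ell_m$ are pairwise non-proportional $\mathbb F$-linear functionals on $\mathbb F^n$. We put
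$$N_i=|\ell_i|,\qquad N=\max_iN_i,\qquad K=\{N\le1\},$$
and assume that
$$0<\mu(K)<1,\qquad \mu\{N_i>1\}>0\ \text{ for every } i.\tag{10}$$
For weights $a_1,\dots,a_m>0$, define the cells
$$C_i=\{x:\ a_i(N_i(x)-1)\ge a_j(N_j(x)-1)\ \text{ for all } j\}.\tag{11}$$
They are closed and symmetric, and they cover $\mathbb F^n$.

For $i\ne j$ the map $(\ell_i,\ell_j):\mathbb F^n\to\mathbb F^2$ is onto, and the set $\{(z_1,z_2):a_i(|z_1|-1)=a_j(|z_2|-1)\}$ is Lebesgue-null. Hence $\mu(C_i\cap C_j)=0$. Also $\mu\{N=1\}=0$. Finally, (11) gives
$$C_i\cap K=C_i\cap\{N_i\le1\}.\tag{12}$$

**Lemma 4.** *The weights can be chosen so that $\mu(C_i\cap K)=\mu(K)\,\mu(C_i)$ for every $i$.*

*Proof.* The case $m=1$ is trivial, so let $m\ge2$. Let $\mu_{\rm in}$ and $\mu_{\rm out}$ be $\mu$ conditioned on $\{N<1\}$ and on $\{N>1\}$, respectively. For $u\in\mathbb R^m$, let $C_i(u)$ be the cells with weights $a_i=e^{u_i}$, and put
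$$M_u(x)=\max_i e^{u_i}(N_i(x)-1).$$
This has the same sign as $N(x)-1$. On $\{N\ne1\}$ we may therefore define
$$\phi_u=\log\frac{M_u}{N-1}=\begin{cases}\displaystyle\max_{i:\,N_i>1}\Big(u_i+\log\frac{N_i-1}{N-1}\Big)&\text{on }\{N>1\},\\[3mm] \displaystyle\min_{i}\Big(u_i+\log\frac{1-N_i}{1-N}\Big)&\text{on }\{N<1\}.\end{cases}$$
The function $\phi_u(x)$ is nondecreasing in each $u_i$, vanishes at $u=0$, and satisfies $\phi_{u+(c,\dots,c)}=\phi_u+c$. It follows that
$$\min_iu_i\le\phi_u\le\max_iu_i,\qquad |\phi_u-\phi_v|\le\max_i|u_i-v_i|.\tag{13}$$
Therefore
$$J(u)=\int\phi_u\,d\mu_{\rm out}-\int\phi_u\,d\mu_{\rm in}$$
is finite and Lipschitz. It is unchanged when a constant is added to all the $u_i$.

*$J$ attains its minimum.* As $\delta\downarrow0$, the sets
$$E_k(\delta)=\{N>1,\ N_k-1\ge\delta(N-1)\}$$
increase to $\{N_k>1\}$. By (10), we can fix $\delta\in(0,1)$ with $\mu_{\rm out}(E_k(\delta))\ge\delta$ for all $k$.

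Normalize $u$ so that $\min_iu_i=u_j=0$, and let $L=\max_iu_i=u_k$. On $\{N>1\}$ we have $\phi_u\ge0$, and on $E_k(\delta)$ we have $\phi_u\ge L+\log\delta$. On $\{N<1\}$ we have $\phi_u\le L$. Taking the index $j$ in the minimum also gives $\phi_u\le-\log(1-N)$ there. Thus
$$J(u)\ge\delta(L+\log\delta)-\int\min\{L,-\log(1-N)\}\,d\mu_{\rm in}.$$
By dominated convergence, the last integral is $o(L)$ as $L\to\infty$. So $J$ tends to $+\infty$ at infinity on the closed set $\{\min_iu_i=0\}$, and attains its minimum over that set at some point $u$. By the invariance of $J$, this $u$ is a minimizer over all of $\mathbb R^m$.

*The first-order condition.* Almost every $x$ has $N(x)\ne1$ and lies in exactly one cell $C_i(u)$. For such $x$, the same index attains $M_v(x)$ for all $v$ close to $u$, so $\phi_v(x)-\phi_u(x)=v_i-u_i$. By (13) and dominated convergence, the partial derivatives of $J$ at $u$ exist, and
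$$0=\partial_iJ(u)=\mu_{\rm out}(C_i(u))-\mu_{\rm in}(C_i(u)).$$
Since $\mu$ is a convex combination of $\mu_{\rm in}$ and $\mu_{\rm out}$, we get $\mu_{\rm in}(C_i(u))=\mu(C_i(u))$. This is the claim. ∎

## 4. The estimate in one cell

Let $\mu$ and $G$ be as in Theorem 1. Define $\lambda>0$ by $G(\lambda)=\mu(K)$, and fix weights as in Lemma 4.

**Lemma 5.** *For every $i$ and every $t\ge1$,*
$$\mu(C_i\cap\{N_i\le t\})\ge G(t\lambda)\,\mu(C_i).$$

*Proof.* We may assume $\mu(C_i)>0$. Let $H$ be the distribution function of $N_i$ under $\mu(\,\cdot\mid C_i)$. By (12) and Lemma 4,
$$H(1)=G(\lambda).\tag{14}$$
We must show that $H(t)\ge G(t\lambda)$ for $t>1$.

The set
$$C_i^+=C_i\cap\{\ell_i\in[0,\infty)\}$$
is convex. Indeed, on the convex set $\{\ell_i\in[0,\infty)\}$, each inequality in (11) reads $a_j(N_j-1)\le a_i(\ell_i-1)$. Its left side is convex and its right side is affine.

*Case (A).* We may assume $H(t)<1$. Put $A_r=C_i^+\cap\{\ell_i>r\}$. By evenness,
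$$\mu(A_r)=\tfrac12\mu(C_i)(1-H(r))\qquad(r\ge0),$$
and $H(0)=0$. Convexity of $C_i^+$ gives $(1-\frac1t)A_0+\frac1tA_t\subset A_1$. By $s$-concavity and inner regularity,
$$1-H(1)\ge\Big(1-\frac1t+\frac1t\,(1-H(t))^s\Big)^{1/s}.$$
For $s=0$ this reads $1-H(1)\ge(1-H(t))^{1/t}$.

For $y\in(0,1)$ we have $G_s^{-1}(y)=(1-(1-y)^s)/s$ if $s\ne0$, and $G_0^{-1}(y)=-\log(1-y)$. So for every $s$ the inequality above rearranges to
$$G_s^{-1}(H(t))\ge t\,G_s^{-1}(H(1))=t\lambda .$$

*Cases (B) and (C).* After an orthogonal or unitary change of coordinates, write $x=(x_1,y)\in\mathbb F\times\mathbb F^{n-1}$ with $\ell_i(x)=x_1/h$ and $h>0$. Write $x_1=hr\omega$ with $r>0$ and $|\omega|=1$, and substitute $y\mapsto\omega y$. Since $w$ and $C_i$ are symmetric, $H$ has the density
$$\eta(r)=c\,r^{d-1}\int_{\mathbb F^{n-1}}\mathbf 1_{C_i^+}(hr,y)\,w(hr,y)\,dy,\qquad r>0,$$
for some constant $c>0$. Let $\rho(r)=\lambda G'(\lambda r)$. We claim that $\eta/\rho$ is log-concave on $(0,\infty)$.

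In case (B), $d=2$ and $\rho(r)=\lambda^2re^{-\lambda r}$. The integral is log-concave in $r$ by Prékopa's theorem, so the claim holds.

In case (C), $\rho(r)$ is proportional to $r^{d-1}e^{-\lambda^2r^2/2}$. Hence
$$\frac{\eta(r)}{\rho(r)}=c'\,e^{-(h^2-\lambda^2)r^2/2}\int_{\mathbb F^{n-1}}\mathbf 1_{C_i^+}(hr,y)\,e^{-|y|^2/2}\,dy .$$
The inclusion $K\subset\{|x_1|\le h\}$ gives $G(\lambda)\le G(h)$, that is, $\lambda\le h$. So the first factor is log-concave, and the claim again follows from Prékopa's theorem.

The set $I=\{r>0:\eta(r)\ge\rho(r)\}$ is therefore an interval. Both $\eta$ and $\rho$ are probability densities, so (14) gives
$$\int_0^1(\eta-\rho)=0=\int_1^\infty(\eta-\rho).$$
Thus $I$ meets both $(0,1)$ and $(1,\infty)$, and so $1\in I$. Hence there is $b\in(1,\infty]$ such that $\eta\ge\rho$ on $[1,b)$ and $\eta<\rho$ on $(b,\infty)$. Since $\int_1^\infty(\eta-\rho)=0$, it follows that
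$$H(t)-G(t\lambda)=\int_1^t(\eta-\rho)\ge0 .\qquad∎$$

## 5. Proof of Theorem 1

Call a set *polyhedral* if it is a finite intersection of sets $\{|\ell|\le1\}$, where each $\ell$ is an $\mathbb F$-linear functional.

**Step 1: a first-order estimate.** *If $K$ is polyhedral and $\mu(K)=G(\lambda)\in(0,1)$, then*
$$\mu((1+\varepsilon)K)\ge G((1+\varepsilon)\lambda)-O(\varepsilon^2)\qquad(\varepsilon\downarrow0).\tag{15}$$
*The implied constant may depend on $K$ and $\mu$.*

Discard every functional with $\mu\{|\ell|>1\}=0$. From each family of proportional functionals, keep only one of largest norm. These operations do not change $\mu(tK)$ for any $t\ge1$. We are now in the setting of Section 3.

Take the weights of Lemma 4 and let $\alpha=\max_{i,j}a_i/a_j$. By Lemma 5, the set
$$S_\varepsilon=\bigcup_i\big(C_i\cap\{N_i\le1+\varepsilon\}\big)$$
has measure at least $G((1+\varepsilon)\lambda)$.

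Suppose that $x\in C_i\cap\{N_i\le1+\varepsilon\}$ and $x\notin(1+\varepsilon)K$. Then $N_j(x)>1+\varepsilon$ for some $j\ne i$, and (11) gives
$$0<a_j(N_j(x)-1)\le a_i(N_i(x)-1)\le a_i\varepsilon .$$
Therefore
$$S_\varepsilon\setminus(1+\varepsilon)K\subset\bigcup_{i\ne j}\{1<N_i\le1+\alpha\varepsilon,\ \ 1<N_j\le1+\alpha\varepsilon\}.$$
The image of $\mu$ under the surjection $(\ell_i,\ell_j)$ is a symmetric $s$-concave measure on $\mathbb F^2$, with $s=0$ in cases (B) and (C). It has a density, which is bounded by (9). So each set in the last union has measure $O(\varepsilon^2)$. This proves (15).

**Step 2: polyhedral sets.** Let $K$ be polyhedral with $\mu(K)\ge G(\lambda)>0$, and let $T>1$. We may assume $\mu(TK)<1$. The function $G^{-1}$ is increasing and $C^1$ on $(0,1)$. So
$$\Lambda(t)=G^{-1}(\mu(tK))$$
is positive and nondecreasing on $[1,T]$, and $\Lambda(1)\ge\lambda$. Applying (15) to $tK$, for $1\le t<T$, gives
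$$\Lambda((1+\varepsilon)t)\ge(1+\varepsilon)\Lambda(t)-O(\varepsilon^2).$$
Thus $(\log\Lambda)'(t)\ge1/t$ wherever the derivative exists. Lebesgue's theorem on monotone functions yields
$$\log\Lambda(T)-\log\Lambda(1)\ge\int_1^T(\log\Lambda)'(t)\,dt\ge\log T .$$
Hence $\Lambda(T)\ge T\lambda$, which is (5).

**Step 3: general sets.** Let $K$ be symmetric and convex with $\mu(K)\ge G(\lambda)>0$. Then $0$ is an interior point of $K$. Boundaries of convex sets are Lebesgue-null, so we may assume that $K$ is closed.

If $x\notin K$, there is an $\mathbb F$-linear functional $\ell$ with $\operatorname{Re}\ell\le1$ on $K$ and $\operatorname{Re}\ell(x)>1$. By symmetry, $|\ell|\le1$ on $K$. Countably many of the open sets $\{|\ell|>1\}$ obtained in this way cover the complement of $K$. So $K$ is the intersection of a decreasing sequence of polyhedral sets $K_m$.

Since $\mu(K_m)\ge G(\lambda)$, Step 2 gives $\mu(tK_m)\ge G(t\lambda)$. Letting $m\to\infty$ proves (5).

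Taking $G=G_0$ gives (6); the cases $\mu(K)\in\{0,1\}$ are trivial. Finally, (6) with $t=\frac{1+\varepsilon}{1-\varepsilon}=1+2\varepsilon+O(\varepsilon^2)$ gives (1) with $\kappa=2$. ∎

## 6. Proof of Theorem 2

As in [Ts], we apply the inequality for sets to sublevel sets. For $v\in(0,1]$ and $t\ge1$, put
$$Q_t(v)=\big(1-t(1-v^s)\big)_+^{1/s},\qquad I_s(v)=\lim_{t\downarrow1}\frac{v-Q_t(v)}{t-1}=\frac{v^{1-s}-v}{s}.$$
For $s=0$ these mean $Q_t(v)=v^t$ and $I_0(v)=-v\log v$. Set $Q_t(0)=I_s(0)=0$. Note that $Q_t(v)\le v$.

Let $g\ge0$ be an even quasi-convex Borel function on $\Omega$. The set $K_\tau=\{x\in\Omega:g(x)\le\tau\}$ is symmetric and convex, and $\{x\in\Omega:g(x/t)\le\tau\}=\Omega\cap tK_\tau$. So Theorem 1(A) gives
$$\mu\{g(\cdot/t)>\tau\}\le Q_t(\mu\{g>\tau\}),\qquad \tau\ge0,\ t\ge1.\tag{16}$$

**Part 3.** Let $s=0$. By Minkowski's integral inequality and (16),
$$\|g(\cdot/t)\|_t\le\int_0^\infty\mu\{g(\cdot/t)>\tau\}^{1/t}\,d\tau\le\int_0^\infty\mu\{g>\tau\}\,d\tau=\|g\|_1 .$$
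Apply this to $g^p$ with $t=q/p$.

**Parts 1 and 2.** Put $v(\tau)=\mu\{f>\tau\}$ and $D(x)=\langle x,\nabla f(x)\rangle$. The latter is defined almost everywhere by Rademacher's theorem.

For $x\in\Omega$, the function $r\mapsto f(rx)$ is continuous and nondecreasing on $[0,1]$. It is constant up to some point and locally Lipschitz after that point, so it is absolutely continuous. Hence $D\ge0$ almost everywhere. By Fubini's theorem in polar coordinates,
$$f(x)-f(x/t)=\int_1^tD(x/u)\,\frac{du}u\qquad\text{for almost every }x\in\Omega .$$
Integrating, substituting $x=uy$ and using (9), we get
$$\int\big(f(x)-f(x/t)\big)\,d\mu(x)=\int_1^tu^{n-1}\int_{\Omega/u}D(y)\,w(uy)\,dy\,du\le\frac{t^n-1}{n}\int D\,d\mu .$$
By (16), the left side is at least $\int_0^\infty\big(v(\tau)-Q_t(v(\tau))\big)\,d\tau$. Divide by $t-1$ and let $t\downarrow1$. Fatou's lemma gives
$$\int_0^\infty I_s(v(\tau))\,d\tau\le\int D\,d\mu .\tag{17}$$

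Suppose $s\ne0$, and write $f=\int_0^\infty\mathbf 1_{\{f>\tau\}}\,d\tau$. If $0<s<1$, Minkowski's inequality gives
$$\|f\|_{1/(1-s)}\le\int_0^\infty v(\tau)^{1-s}\,d\tau .$$
If $s<0$, the exponent $1/(1-s)$ lies in $(0,1)$ and this inequality is reversed. Since $\int_0^\infty v=\|f\|_1$, in both cases
$$\frac{\|f\|_{1/(1-s)}-\|f\|_1}{s}\le\int_0^\infty I_s(v(\tau))\,d\tau .$$
Together with (17), this proves part 2.

Suppose $s=0$. By homogeneity we may assume $\int f\,d\mu=1$. Whenever $v(\tau)>0$, Jensen's inequality gives
$$\int_{\{f>\tau\}}\log f\,d\mu\le v(\tau)\log\Big(\frac1{v(\tau)}\int_{\{f>\tau\}}f\,d\mu\Big)\le I_0(v(\tau)).$$
Integrate over $\tau>0$. Fubini's theorem applies because the negative part of $f\log f$ is bounded. We obtain $\operatorname{Ent}_\mu f\le\int_0^\infty I_0(v(\tau))\,d\tau$, and (17) gives (7).

**Optimality in part 1.** Under $\mu$, the variable $|x_1|$ has a density that is continuous on some interval $[0,r_0)$, with value $c>0$ at $0$. Fix $k\ge1$ and let $f=\min\{1,|x_1|/\delta\}^k$. As $\delta\downarrow0$,
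$$\int f\,d\mu=1-\frac{ck}{k+1}\,\delta+o(\delta),\qquad \int f\log f\,d\mu=-\frac{ck}{(k+1)^2}\,\delta+o(\delta).$$
Therefore
$$\operatorname{Ent}_\mu f=\frac{ck^2}{(k+1)^2}\,\delta+o(\delta),\qquad\text{while}\qquad\int\langle x,\nabla f\rangle\,d\mu=\frac{ck}{k+1}\,\delta+o(\delta).$$
The ratio tends to $k/(k+1)$, which is arbitrarily close to $1$.

Likewise, for $K=\{|x_1|<\delta\}$ the two sides of (1) are $2c\delta+o(\delta)$ and $\kappa c\delta+o(\delta)$. This forces $\kappa\le2$. ∎

## 7. Proof of Theorem 3

We use the single-crossing argument that [LO] attribute to Szarek. Let $F(t)=\mu\{N\le t\}$. Since $\mu$ has a density and $N\not\equiv0$, the function $F$ is continuous and $F(0)=0$. By Theorem 1, for every $c>0$,
$$F(t)\ge G(ct)\ \Longrightarrow\ F(t')\ge G(ct')\qquad(t'\ge t>0).\tag{18}$$

We first check integrability. Choose $t_0$ with $F(t_0)=\frac12$, and $c_1,c_2>0$ with $G(c_1t_0)<\frac12<G(c_2t_0)$. By (18), $F(t)\ge G(c_1t)$ for $t\ge t_0$, and $F(t)\le G(c_2t)$ for $t\le t_0$. The variable $R$ has finite moments of every order $r>-d$, so the same is true of $N$.

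Now choose $c$ so that $\|R/c\|_p=\|N\|_p$, and put $\Delta(t)=F(t)-G(ct)$. For $r>-d$ with $r\ne0$,
$$\int_0^\infty t^{r-1}\Delta(t)\,dt=\frac1r\Big(\mathbb E(R/c)^r-\int N^r\,d\mu\Big).$$
For $r=0$ the integral equals $\mathbb E\log(R/c)-\int\log N\,d\mu$. In all cases it has the sign of $\|R/c\|_r-\|N\|_r$. In particular, it vanishes at $r=p$, so $\Delta$ is not negative everywhere.

By (18), there is therefore $t_*\in[0,\infty)$ with $\Delta\le0$ on $(0,t_*)$ and $\Delta\ge0$ on $(t_*,\infty)$. Consequently
$$\int_0^\infty t^{q-1}\Delta(t)\,dt=\int_0^\infty t^{p-1}\big(t^{q-p}-t_*^{\,q-p}\big)\Delta(t)\,dt\ge0 .$$
Thus $\|N\|_q\le\|R/c\|_q$, which is the assertion. For $G=G_0$ we have $\mathbb ER^r=\Gamma(r+1)$, and (8) follows. ∎
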